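# Locally Correctable Codes at Shannon Capacity in Computationally Bounded Channels

Claude

*Autonomous unpublished manuscript*

## Abstract

A local decoder recovers one bit of a message from a few bits of a corrupted codeword. Against unbounded channels, no code of constant rate is known to allow this with polylogarithmically many queries. Such codes exist against computationally bounded channels, but earlier constructions need keys, a random oracle or obfuscation, or let the decoder refuse to answer, as in the relaxed codes of Blocki, Gandikota, Grigorescu and Zhou.

We determine the best rate and locality against channels computed by circuits of size $n^c$, with no key and no public seed. Assume that $\mathsf E$ requires circuits of exponential size. For every $p<1/4$ and $\epsilon>0$ we construct explicit binary codes, with randomized encoding, that have rate $1-H(p)-\epsilon$ and tolerate a $p$ fraction of errors. Every bit of the message and of the codeword can be recovered with $O(\log n)$ queries. The rate, the threshold $1/4$ and the order of the locality are optimal.

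Even without locality, explicit codes of this rate were known only under hardness against nondeterministic circuits. Our construction extends to channels of exponential size, and in that range its assumption is necessary as well as sufficient. The new ingredient is a hidden watermark that lets the decoder tell the sender's randomness from forgeries planted by the channel.

## 1 Introduction

An error-correcting code maps a message of $k$ bits to a codeword of $n$ bits, so that the message survives when a channel flips a $p$ fraction of the codeword. Its *rate* is $k/n$. If the flips are random, the best rate is Shannon's $1-H(p)$, where $H$ is the binary entropy function. If an unbounded adversary chooses them, the best rate is strictly smaller.

A *locally decodable code* (LDC) lets the receiver recover any message bit from a few queries to the received word [KT00]. A *locally correctable code* (LCC) does the same for codeword bits. The number of queries is the *locality*. At constant rate and constant error, the best published locality is $\exp(O(\sqrt{\log n\log\log n}))$ [KMRS17].

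*Relaxed* decoders may output $\bot$ when they notice corruption [BGHSV06, GRR18]. With this concession, locality $(\log n)^{2+o(1)}$ is possible at constant rate [KM24, CY24]. The channel, however, can then silence any particular bit it wishes.

**Computationally Bounded, Adversarial Channels.** Lipton [Lip94] proposed to limit the computation of the channel. In his model, a secret key shared by the sender and receiver yields LDCs of constant rate and small locality [OPS07]. Blocki, Gandikota, Grigorescu and Zhou [BGGZ18] asked what can be done without keys. Using only the public seed of a hash function, they obtained constant rate and polylogarithmic locality, but for relaxed decoding. Full decoding without keys was later obtained against channels with fewer resources than the decoder, using a random oracle [BKZ20] or obfuscation [ABB22].

A parallel line of work seeks the optimal rate without locality. Guruswami and Smith [GS16] introduced codes with a randomized encoder and no shared secret, for channels computed by circuits of size $n^c$. Shaltiel and Silbak attained rate $1-H(p)$ in this model for $p<1/4$. Their first construction was randomized [SS22], and their second assumed hardness against nondeterministic circuits [SS24].

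We show that full local correction, optimal rate and the absence of any setup can be had together, under hardness against ordinary circuits. Appendix A discusses earlier work further.

## 2 Our Contributions

We use the channel model of [GS16], with a local decoder.

**Definition 2.1.** A *stochastic local code* is a pair $(\mathsf{Enc},\mathsf{Dec})$ of randomized algorithms that share no randomness.

- $\mathsf{Enc}$ maps a message $x\in\{0,1\}^k$ to a codeword $z\in\{0,1\}^n$.
- $\mathsf{Dec}$ has oracle access to a word $w\in\{0,1\}^n$. It receives a *request*, which names one bit of the message or one bit of the codeword, and outputs a bit.

**Definition 2.2.** A *$(p,S)$-channel* is a circuit $A:\{0,1\}^n\to\{0,1\}^n$ of size at most $S$ that changes at most $pn$ bits of every input. A round of communication proceeds as follows.

1. The adversary, knowing the code, chooses $x$ and $A$.
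2. The sender computes $z\leftarrow\mathsf{Enc}(x)$.
3. The receiver gets oracle access to $w=A(z)$.

The round is *$\nu$-good* if, for every request, $\mathsf{Dec}^w$ outputs the requested bit of $x$ or $z$ with probability at least $1-\nu$.

**Definition 2.3 (Computational locally correctable codes).** The code is a *$(q,p,S,\nu)$-CLCC* if $\mathsf{Dec}$ makes at most $q$ queries and, for every $x$ and every $(p,S)$-channel, the round is $\nu$-good with probability at least $1-\nu$ over the coins of $\mathsf{Enc}$.

Randomized channels are covered by averaging over their coins.

We say that *$\mathsf E$ requires exponential size* if, for some $\beta>0$, some language in $\mathsf E=\mathsf{DTIME}(2^{O(t)})$ needs circuits of size $2^{\beta t}$ on all sufficiently large input lengths $t$. This is the assumption under which Impagliazzo and Wigderson proved $\mathsf P=\mathsf{BPP}$ [IW97].

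**Theorem 2.4.** *Assume that $\mathsf E$ requires exponential size. For all constants $0<p<1/4$ and $\epsilon>0$ there is $\alpha>0$ such that the following holds for all large $n$ and all integers $S$ with $n\le S\le 2^{\alpha n}$.*

*There is an $(O(\log S),\,p,\,S,\,1/S)$-CLCC of length $n$ and rate at least $1-H(p)-\epsilon$. Given $n$ and $S$, its algorithms run in time $\mathrm{poly}(S)$. It also has a deterministic $\mathrm{poly}(S)$-time decoder that reads all of $w$ and outputs $x$ with probability at least $1-1/S$ over the coins of $\mathsf{Enc}$.*

*In particular, for $S=n^c$ the locality is $O(\log n)$ and the running time is polynomial.*

The rate is optimal by Shannon's converse, since these channels can simulate random noise. For $p>1/4$ no positive rate is possible [GS16]. The locality for $S=n^c$ is optimal too, even if the error probability is only required to be a constant.

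**Theorem 2.5.** *Every $(q,p,n,1/20)$-CLCC of length $n$ and rate $R$ satisfies $q\,(4/R)^q>pn/1000$. Thus $q=\Omega(\log n)$ when $p$ and $R$ are positive constants.*

Finally, Theorem 2.4 cannot be proved from a weaker assumption.

**Theorem 2.6.** *If the conclusion of Theorem 2.4 holds, then $\mathsf E$ requires exponential size.*

**Remark 2.7.** If a public random seed is allowed, as in [BGGZ18], then Theorem 2.4 holds with no assumption. The seed has length $\mathrm{poly}(S)$, and the circuit may be chosen after the seed. Appendix B gives the proof.

**Remark 2.8.** Our algorithms take more time than the channel does, as in [GS16, SS22, SS24]. Taking $S$ slightly superpolynomial handles all polynomial-size channels at once, with negligible error and locality slightly above $\log n$, but in superpolynomial time. The relaxed codes of [BGGZ18] run in one fixed polynomial time against all efficient channels. We do not achieve that for full decoding.

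### 2.1 Technical Ingredients

**Scrambling.** Following [Lip94, OPS07], we encode the message in small blocks, permute the positions and add a mask. A channel that cannot predict the permutation or the mask causes errors that look random in each block. We derive both from a short seed $s$. A decoder that knows $s$ can then work locally at Shannon's rate.

The codeword must therefore carry $s$, in a form that the decoder can read and the channel cannot. The difficulty is that the channel can plant other seeds, which it knows in advance. Close to capacity, it is also cheap to push a word within decoding distance of the code for a planted seed. Earlier work builds *evasive* codes, for which this push is computationally hard [SS22, SS24]. We allow the push and make it harmless.

**Watermarks.** A second seed $\sigma$ chooses one secret position in each block. The pair $y=(s,\sigma)$ prescribes the bits at these positions. The encoder complements each block if necessary, so that the prescribed bits appear. The result is still a valid codeword for $s$, and the secret positions stay hidden even from someone who knows $s$. By sampling $O(\log S)$ bits, the decoder finds a constant-size list containing every $y'$ whose watermark is strongly present in $w$.

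**Identifying the true seed.** For each candidate $s'$, let $\mathsf{Cl}_{s'}(w)$ be the word obtained by correcting $w$ as though $s'$ were the true seed. We call this a *cleaning*. True and false watermarks respond to cleaning differently.

- Cleaning with the true seed almost restores the codeword, so it erases every planted watermark.
- Cleaning with any seed changes at most about a $p$ fraction of $w$, so the result is within distance about $2p<1/2$ of the codeword. The changes cannot be aimed at the secret positions, so the true watermark survives.

The decoder chooses the one watermark that survives all the cleanings.

**Two generators.** Cleaning depends on $s$ alone, and we make $\sigma$ longer than $s$. The generator seeded by $\sigma$ can then fool a circuit that tries every possible cleaning. This is why hardness against ordinary circuits suffices.

## 3 Construction of the CLCC

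Logarithms are to base two, and $\Delta$ denotes relative Hamming distance. Choose a constant $\gamma>0$ with
$$4p+12\gamma\le 1,\qquad H(p+2\gamma)+3\gamma\le H(p)+\epsilon,$$
and put $p'=p+2\gamma<1/4$. Choose a constant power of two $\ell\ge 1/\gamma$ so large that, with $\delta=\ell^{-2}$,
$$e^{-2\gamma^2\ell}+\ell\,2^{-\gamma\ell}\le\frac\delta2,\qquad H(2\delta)\le\frac{\gamma}{2\ell},\qquad \log\ell+2\le\gamma\ell. \tag{1}$$
Put $\eta=1/(32\ell)$ and $N=\lceil 18\,\delta^{-1}\log S\rceil$.

We may assume that $N\ell$ divides $n$. Otherwise we apply the construction to the largest multiple below $n$, with slightly larger $p$ and smaller $\epsilon$, and append zeros. There are only $O(\alpha n)$ such zeros, so this loses nothing for small $\alpha$.

The codeword has $B=n/\ell$ *blocks* of $\ell$ bits, grouped into *chunks* of $N$ blocks. Positions within a block are indexed by $J=\mathbb F_2^{\log\ell}$. The next three lemmas are proved in Appendix B.

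**Lemma 3.1 (Inner code).** *There is a linear code $\mathcal C\subseteq\mathbb F_2^J$ that contains all affine functions on $J$, has dimension at least $(1-H(p')-\gamma)\ell-1$, and has the following property. Call $e$ decodable if it is the only vector of weight at most $p'\ell$ in $e+\mathcal C$. For each integer $u\le p'\ell$, all but an $\ell2^{-\gamma\ell}$ fraction of the vectors of weight $u$ are decodable.*

The *inner decoder* replaces $f$ by $f+e$ if $f+\mathcal C$ contains a decodable $e$, and otherwise leaves $f$ unchanged. It never changes more than $p'\ell$ bits.

Fix a linear isomorphism $E$ from $\mathbb F_2^{k_0}$ onto a complement of the affine functions in $\mathcal C$. By (1), $k_0\ge(1-H(p')-2\gamma)\ell$. Every word of $\mathcal C$ has a unique expression
$$j\mapsto E(\xi)(j)+\langle r,j\rangle+a,\qquad \xi\in\mathbb F_2^{k_0},\ r\in J,\ a\in\mathbb F_2.$$
We call $(\xi,r)$ its *symbol*.

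**Lemma 3.2 (Outer code).** *A systematic binary linear code of length $N$, distance greater than $2\delta N$ and dimension $N_0\ge(1-\gamma/\ell)N$ can be constructed and decoded in time $\mathrm{poly}(S)$.*

We apply the outer code to symbols, one bit at a time. It then corrects $\delta N$ wrong symbols. The first $N_0$ blocks of a chunk are *systematic*, and the others are *parity* blocks.

**Lemma 3.3 (Separating watermarks).** *Suppose $m\le\eta^2B/8$. For each $y\in\mathbb F_2^m$, let a string $g_y\in\mathbb F_2^n$ and a set $W_y\subseteq[n]$ of size $B$ be given. In time $\mathrm{poly}(n,2^m)$ one can find a matrix $\Lambda\in\mathbb F_2^{n\times m}$ such that the strings $v_y=g_y+\Lambda y$ satisfy*
$$\sum_{t\in W_y\cap W_{y'}}(-1)^{v_y[t]+v_{y'}[t]}\le\eta B\qquad\text{whenever } y\ne y'.$$

**Seeds.** We use the generators $G_M$ of Fact B.1. They have seed length $O(\log M)$ and fool circuits of size $M$, even when the circuit sees the seed. Let $K\ge3$ be an absolute constant large enough for the two circuits in Appendix C.

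- Put $S_1=S^K$, and let $m_1$ be the seed length of $G_{S_1}$. For a seed $s$, we read from $G_{S_1}(s)$ a mask $\mu_s\in\mathbb F_2^n$ and $n$ keys of $4\lceil\log S\rceil$ bits. Sorting the keys, with ties broken by index, gives a bijection $\pi_s:[B]\times J\to[n]$.
- Put $S_2=2^{m_1}S^K$, and let $m_2$ be the seed length of $G_{S_2}$. For a seed $\sigma$, we read from $G_{S_2}(\sigma)$ offsets $j_1,\dots,j_B\in J$ and a string $g\in\mathbb F_2^n$.

Both $m=m_1+m_2$ and $N$ are $O(\log S)$. Hence for small enough $\alpha$,
$$N\ell\le\gamma n,\qquad m\le\eta^2B/8,\qquad 2^{m+1}e^{-\gamma^2B/(2\ell)}\le S^{-2}. \tag{2}$$

For $y=(s,\sigma)$, put $W_y=\{\pi_s(b,j_b):b\in[B]\}$ and $g_y=g$. Lemma 3.3 gives $\Lambda$ and the strings $v_y$. The *score* of $y$ in a word $u\in\mathbb F_2^n$ is
$$\mathsf{sc}_y(u)=\frac1B\sum_{t\in W_y}(-1)^{u[t]+v_y[t]}.$$

### 3.1 Enc Algorithm

> **$\mathsf{Enc}(x)$**
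>
> *Input:* a message consisting of one piece $\xi_b\in\mathbb F_2^{k_0}$ for each systematic block $b$.
>
> 1. Choose $y=(s,\sigma)$ uniformly. For each systematic block $b$, choose $r_b\in J$ uniformly and independently.
> 2. In each chunk, apply the outer code to the symbols $(\xi_b,r_b)$. This defines $(\xi_b,r_b)$ for the parity blocks.
> 3. For each $b\in[B]$ and $j\in J$, at position $t=\pi_s(b,j)$ write
> $$z[t]=E(\xi_b)(j)+\langle r_b,j\rangle+a_b+\mu_s[t].$$
> Here $a_b$ is the unique bit for which $z[t]=v_y[t]$ when $j=j_b$.

Thus $z$ agrees with $v_y$ on $W_y$. The rate is
$$\frac{N_0}{N}\cdot\frac{k_0}{\ell}\ \ge\ 1-H(p')-3\gamma\ \ge\ 1-H(p)-\epsilon.$$

### 3.2 Dec Algorithm

For a seed $s'$, define $\mathsf{Cl}_{s'}(w)$ as follows. Add $\mu_{s'}$ to $w$, cut the result into blocks using $\pi_{s'}$, and run the inner decoder on each block. Then put the bits back in place and add $\mu_{s'}$ again. One bit of $\mathsf{Cl}_{s'}(w)$ can be computed with $\ell$ queries to $w$, and $\Delta(\mathsf{Cl}_{s'}(w),w)\le p'$ always holds.

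Let $T$ be a sufficiently large constant multiple of $\log S$.

> **$\mathsf{Dec}^w$**
>
> 1. *List.* Query $T$ independent uniform positions $t_1,\dots,t_T$. For every $y'$, estimate $\mathsf{sc}_{y'}(w)$ by
> $$\frac{\ell}{T}\sum_{i:\ t_i\in W_{y'}}(-1)^{w[t_i]+v_{y'}[t_i]}.$$
> Let $\mathcal L$ be the set of $y'$ whose estimate is at least $3/8$. If $|\mathcal L|>32\ell$, output $0$.
> 2. *Select.* For all $y'$ and $y''=(s'',\sigma'')$ in $\mathcal L$, estimate $\mathsf{sc}_{y'}(\mathsf{Cl}_{s''}(w))$ from $T$ independent uniform positions of $W_{y'}$. Keep $y'$ if all its estimates exceed $6\gamma$. Unless exactly one candidate is kept, output $0$.
> 3. *Answer.* Using the kept candidate, read and clean the chunk that contains the requested bit. Decode its symbols with the outer code, treating a block outside $\mathcal C$ as an arbitrary symbol. Recompute the chunk as in Step 3 of $\mathsf{Enc}$, and output the requested bit.

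The analysis rests on the following lemma, proved in Appendix C.

**Lemma 3.4.** *Fix a message and a $(p,S)$-channel. Let $y=(s,\sigma)$ be the encoder's seeds. With probability at least $1-6/S^2$, all of the following hold.*

- **(a)** *In every chunk, $\mathsf{Cl}_s(w)$ differs from $z$ in at most $\delta N$ blocks.*
- **(b)** *$\mathsf{sc}_y(w)\ge1/2$, and $\mathsf{sc}_y(\mathsf{Cl}_{s'}(w))\ge7\gamma$ for every seed $s'$.*
- **(c)** *$\mathsf{sc}_{y'}(z)\le3\gamma$ for every $y'\ne y$.*

**Lemma 3.5.** *In any word $w$, at most $32\ell$ candidates have score at least $1/4$.*

*Proof.* Let $\psi_{y'}\in\mathbb R^n$ equal $(-1)^{v_{y'}[t]}$ on $W_{y'}$ and zero elsewhere. These vectors have squared norm $B$, and their pairwise inner products are at most $\eta B$ by Lemma 3.3. Suppose $h\ge1$ candidates have score at least $1/4$.

Apply Cauchy–Schwarz to the sum of their vectors and the vector $((-1)^{w[t]})_t$, whose squared norm is $\ell B$. This gives
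$$(hB/4)^2\le\ell B\,(hB+h^2\eta B).$$
Hence $h/16\le\ell+h/32$, so $h\le32\ell$. ∎

**Proof of Theorem 2.4.** The decoder makes at most $T+(32\ell)^2T\ell+N\ell=O(\log S)$ queries. Both algorithms run in time $\mathrm{poly}(S)$, because there are $2^m=\mathrm{poly}(S)$ candidates.

Suppose that (a), (b) and (c) hold. All the estimates are unbiased, so Hoeffding's inequality applies to them.

- Some estimate in Step 1 is off by at least $1/8$ with probability at most $2^{m+1}e^{-T/(128\ell^2)}$.
- Some estimate in Step 2 is off by at least $\gamma$ with probability at most $2(32\ell)^2e^{-\gamma^2T/2}$.

By the choice of $T$, these bounds sum to at most $1/S$. Assume that neither event occurs.

By (b), $y\in\mathcal L$. Every member of $\mathcal L$ has score at least $1/4$ in $w$, so $|\mathcal L|\le32\ell$ by Lemma 3.5. Again by (b), $y$ is kept in Step 2.

Now let $y'\ne y$ belong to $\mathcal L$. By (a), $\mathsf{Cl}_s(w)$ differs from $z$ in at most $\delta n\le\gamma B$ positions. Together with (c), this gives
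$$\mathsf{sc}_{y'}(\mathsf{Cl}_s(w))\le3\gamma+2\gamma=5\gamma.$$
So $y'$ fails the test in which $y''=y$.

Step 3 therefore uses the true seeds. By (a), the outer decoder recovers every symbol of the chunk. The symbols contain the message pieces, and with $y$ they determine the bits $a_b$. Hence the answer is correct for both kinds of request.

The round is thus $1/S$-good with probability at least $1-6/S^2\ge1-1/S$. The deterministic decoder computes all scores exactly and runs Step 3 on every chunk. ∎

## 4 Optimality of the Locality and the Assumption

### 4.1 Locality

We follow the sampling method of [KT00, DJKLR02]. Adaptive queries are handled by a Horvitz–Thompson estimator, a tool also used for relaxed codes in [GGS26].

**Proof of Theorem 2.5.** Suppose that $q(4/R)^q\le pn/1000$, and put $\theta=R/2$. Let $U\subseteq[n]$ contain each position independently with probability $\theta$. We show that each message bit can be guessed from $(U,z|_U)$.

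Fix a message index $i$. The decoder is a distribution over decision trees $\tau$ of depth at most $q$, each with fewer than $2^q$ query nodes. Call a position *heavy* if it occurs in $\tau$ with probability greater than $2^q/(pn)$. There are fewer than $pn$ heavy positions, so setting them to zero is a $(p,n)$-channel.

Fix $z$, and run $\tau$ on the output of this channel. Let $o_\tau\in\{0,1\}$ be its answer, and let $P_\tau$ be the set of non-heavy positions it reads. Define
$$Y=\mathbb E_\tau\big[\,o_\tau\,\theta^{-|P_\tau|}\,\mathbf 1[P_\tau\subseteq U]\,\big].$$
This is a function of $(U,z|_U)$: simulate each tree until it halts or asks for a non-heavy position outside $U$. Its mean over $U$ is $\mathbb E_\tau[o_\tau]$.

The terms for $\tau$ and $\tau'$ are independent unless $P_\tau$ meets $P_{\tau'}$, and their covariance is at most $\theta^{-q}$. For independent $\tau$ and $\tau'$, the two sets meet with probability at most $q2^q/(pn)$. Therefore
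$$\mathrm{Var}(Y)\le \frac{q\,(2/\theta)^q}{pn}\le10^{-3}.$$
By Chebyshev's inequality, $Y$ is within less than $1/6$ of its mean except with probability $0.036$. In a good round, that mean is within $1/20$ of $x_i$. So rounding $Y$ gives $x_i$ with probability greater than $0.9$.

For uniform $x$, Fano's inequality now gives $I(x;z|_U\mid U)\ge k(1-H(0.1))>0.53k$. But this information is at most $\mathbb E|U|=\theta n=k/2$, a contradiction. ∎

### 4.2 The Hardness Assumption

Shaltiel and Silbak observed that explicit codes of this rate imply circuit lower bounds [SS24]. We apply their observation at exponential size.

**Proof of Theorem 2.6.** Fix $0<p<1/4$. By the Elias–Bassalygo bound, binary codes of relative distance $2p-o(1)$ have rate at most $1-H(\rho)+o(1)$, where $\rho=(1-\sqrt{1-4p})/2>p$. Choose $\epsilon<H(\rho)-H(p)$. Take the codes with $S=\lfloor2^{\alpha n}\rfloor$, for a small rational $\alpha>0$, and let $D$ be their deterministic decoder.

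Let $A(z)$ be the first word $w$ within distance $pn$ of $z$ for which $D(w)\ne D(z)$. If there is no such word, let $A(z)=z$. This function is computable in time $2^{O(n)}$.

Suppose that $A$ has a circuit of size $S$. The code then works against both $A$ and the identity channel. So every message $x$ has a codeword $z$ with $D(z)=D(A(z))=x$. By the definition of $A$, the whole ball of radius $pn$ around this $z$ decodes to $x$. The balls for different messages are disjoint, which contradicts the Elias–Bassalygo bound for large $n$.

Hence, for all large $n$, some output bit of $A$ needs circuits of size $2^{\alpha n}/n$. Consider the language that reads an input of length $t$ as a word $z$ of length $\lfloor t/2\rfloor$ followed by an index, and returns that bit of $A(z)$. It lies in $\mathsf E$ and requires size $2^{\Omega(t)}$ for all large $t$. ∎

## A Expanded Discussion of Related Work

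**Local Codes in Computationally Bounded Channels.** The permutation and mask that we use appear, with a shared secret key, in [OPS07]. Public-key LDCs begin with [HO08]. The keyless codes of [BKZ20, ABB22] embed a key in the codeword in a form that is too expensive for the channel to recover, and our watermark plays a similar role. Those codes have constant rate and polylogarithmic locality. Cheng, Li and Zheng [CLZ20] study randomized encoders with shared randomness, or against channels that do not see the codeword. Block and Blocki [BB23] obtain relaxed codes from digital signatures.

**Non-Local Codes in Computationally Bounded Channels.** Hiding the scrambling seed inside the codeword and recovering a list of candidates is due to Guruswami and Smith [GS16]. Under our assumption, Shaltiel and Silbak [SS16] obtained explicit *list*-decodable codes at capacity. They also combine a linear encoding of the seed with the output of a generator, as our strings $v_y$ do. Unique decoding at capacity is the subject of [SS22, SS24]. With a public seed and cryptographic assumptions, Lu, Silbak and Wichs [LSW25] handle all efficient channels in fixed polynomial time, at the rate of the best efficiently list-decodable codes.

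**Sources of the Techniques.** Choosing a coset representative to force prescribed bits goes back to coding for defective memories [KuT74]. To our knowledge, selecting the seed by testing each watermark in every cleaning is new, as is the two-generator argument that justifies it.

## B Additional Background: Generators, Small Codes and Watermarks

The following fact is the only place where the hardness assumption is used. The generator is that of [NW94, IW97]. That its seed may be revealed is shown in [KMS12].

**Fact B.1.** *If $\mathsf E$ requires exponential size, there is a constant $d$ with the following property. For every large $M$ there is a function $G_M:\{0,1\}^{\lceil d\log M\rceil}\to\{0,1\}^M$, computable uniformly in time $\mathrm{poly}(M)$, such that every circuit $C$ of size at most $M$ satisfies*
$$\big|\Pr[C(\sigma,G_M(\sigma))=1]-\Pr[C(\sigma,u)=1]\big|\le1/M,$$
*where $\sigma$ and $u$ are uniform and independent.*

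**Proof of Remark 2.7.** Let $G_M$ be a uniformly random table, with $d=5$. By Hoeffding's inequality, a fixed circuit violates the displayed bound with probability at most $2e^{-2M^3}$. There are $2^{O(M\log M)}$ circuits, so with probability at least $1-2^{-M}$ none violates it. Take the tables for $M=S_1$ and $M=S_2$ as the public seed. ∎

**Proof of Lemma 3.1.** Let $h=\lceil(H(p')+\gamma)\ell\rceil$. Choose a uniformly random linear map from $\mathbb F_2^J$ to $\mathbb F_2^h$ that vanishes on the affine functions, and let $\mathcal C$ be its kernel. The dimension of $\mathcal C$ is at least $\ell-h$.

Let $e\ne e'$ both have weight at most $p'\ell$. Their sum has weight strictly between $0$ and $\ell/2$, so it is not affine. It therefore lies in $\mathcal C$ with probability $2^{-h}$. There are at most $2^{H(p')\ell}$ choices of $e'$, so $e$ fails to be decodable with probability at most $2^{-\gamma\ell}$.

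For each weight $u\le p'\ell$, take the fraction of vectors of weight $u$ that are not decodable. The sum of these fractions has expectation at most $\ell2^{-\gamma\ell}$. Some map achieves this bound, and it can be found by exhaustive search because $\ell$ is constant. ∎

**Proof of Lemma 3.2.** Varshamov's greedy procedure gives a parity-check matrix with $\lceil H(2\delta)N\rceil$ rows in which any $\lfloor2\delta N\rfloor$ columns are independent. The number of rows is at most $(\gamma/\ell)N$, by (1) and because $N\ge2\ell/\gamma$. Reorder the coordinates to make the code systematic. Construction and exhaustive decoding take time $2^{O(N)}=\mathrm{poly}(S)$. ∎

**Proof of Lemma 3.3.** Put $\kappa=\eta/2$ and $\chi_t(y,y')=(-1)^{v_y[t]+v_{y'}[t]}$. We fix the rows of $\Lambda$ in order. After $i$ rows, let
$$\Phi_i=\sum_{y\ne y'}\ \prod_{t\in W_y\cap W_{y'},\ t\le i}\big(1+\kappa\,\chi_t(y,y')\big).$$
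Initially $\Phi_0\le2^{2m}$.

If the next row is uniform, then each new sign is uniform, since $y+y'\ne0$. So the expectation of $\Phi_{i+1}$ is $\Phi_i$. Trying all $2^m$ rows, we find one with $\Phi_{i+1}\le\Phi_i$.

All terms are positive, so at the end each product is at most $2^{2m}$. Take logarithms and use $\ln(1+\kappa\chi)\ge\kappa\chi-\kappa^2$. For every pair this gives
$$\sum_{t\in W_y\cap W_{y'}}\chi_t(y,y')\ \le\ \kappa B+\frac{2m}{\kappa}\ \le\ \eta B,$$
where the last step uses $m\le\eta^2B/8$. ∎

## C Analysis of the Channel

We prove Lemma 3.4. Fix the message $x$ and the channel $A$. Write $r$ for the random vectors of the systematic blocks, $j=(j_b)_b$ for the offsets, and $a=(a_b)_b$.

### C.1 False Watermarks Are Absent from the Codeword

Fix $y$ and $y'\ne y$, so that only $r$ is random. Split the sum $B\cdot\mathsf{sc}_{y'}(z)$ over $W_{y'}$ into three parts.

1. *Positions in $W_y$.* Here $z=v_y$, so by Lemma 3.3 they contribute at most $\eta B\le\gamma B$.
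2. *Other positions in parity blocks.* There are at most $(\gamma/\ell)n=\gamma B$ of them.
3. *The remaining positions.* Each has the form $t=\pi_s(b,i)$, with $b$ systematic and $i\ne j_b$. Substituting the value of $a_b$ shows that $z[t]$ equals $\langle r_b,i+j_b\rangle$ plus a term that does not depend on $r$. So $z[t]$ is uniform.

In the third part, distinct blocks make independent contributions of mean zero. The contribution of block $b$ has absolute value at most $n_b$, the number of positions of $W_{y'}$ in that block. Since $n_b\le\ell$ and $\sum_b n_b\le B$, we have $\sum_b n_b^2\le\ell B$.

By Hoeffding's inequality, the third part exceeds $\gamma B$ with probability at most $e^{-\gamma^2B/(2\ell)}$. A union bound over $y'$ and (2) show that (c) fails with probability at most $S^{-2}$.

### C.2 The True Watermark Survives Every Cleaning

Let *Experiment 1* be the real experiment with $G_{S_2}(\sigma)$ replaced by a uniform string. The offsets, the set $W_y$, the string $v_y=g+\Lambda y$ and the score $\mathsf{sc}_y$ are now defined from that string. The matrix $\Lambda$ and all the pairs $(\pi_{s'},\mu_{s'})$ stay the same.

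Fix $s$ and $r$. Then "(a) and (b) hold" can be decided by a circuit whose input is $\sigma$ and the generator's output. The circuit has the symbols, $\Lambda$, and every pair $(\pi_{s'},\mu_{s'})$ hardwired. It builds $z$, runs $A$, and computes all $2^{m_1}$ cleanings and their scores.

Since $m\le n$, this takes $S+2^{m_1}\mathrm{poly}(n)$ gates, where the polynomial has an absolute degree. For a suitable $K$ this is at most $S_2$. By Fact B.1, the probability of "(a) and (b)" differs by at most $S^{-2}$ between the real experiment and Experiment 1.

In Experiment 1, $v_y$ is uniform and independent of $(s,\sigma,r,j)$. Each $a_b$ is the bit of $v_y$ at its own position $\pi_s(b,j_b)$, plus a function of $(s,r,j)$. Hence **$a$ is uniform and independent of $(s,r,j)$**.

The word $z$ is a function of $(s,r,a)$, and so are $w$ and all its cleanings. Condition on $(s,r,a)$. These words are then fixed, while the offsets $j_b$ remain independent and uniform.

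Let $u$ be $w$ or one of its cleanings. Because $v_y=z$ on $W_y$, the score $\mathsf{sc}_y(u)$ is the average of $B$ independent signs $(-1)^{u[t]+z[t]}$, with $t$ uniform in each block. Its mean is $1-2\Delta(u,z)$. It falls more than $\gamma$ below this mean with probability at most $e^{-\gamma^2B/2}$. By (2), this happens for some $u$ with probability at most $S^{-2}$.

Otherwise, we use $\Delta(w,z)\le p$ and $\Delta(\mathsf{Cl}_{s'}(w),z)\le p+p'$ to obtain
$$\mathsf{sc}_y(w)\ge1-2p-\gamma\ge\tfrac12,\qquad \mathsf{sc}_y(\mathsf{Cl}_{s'}(w))\ge1-4p-5\gamma\ge7\gamma.$$
So (b) fails in Experiment 1 with probability at most $S^{-2}$.

### C.3 The True Cleaning Restores Most Blocks

In Experiment 1, the variables $s$, $r$ and $a$ are independent. For fixed $(r,a)$, event (a) can be decided from $G_{S_1}(s)$ alone: sort the keys, build $z$, run $A$, clean once and compare.

This takes $S+\mathrm{poly}(n)$ gates, again with an absolute degree, which is at most $S_1$ for a suitable $K$. Replacing $G_{S_1}(s)$ by a uniform string therefore changes the probability of (a) by at most $S^{-2}$. Two keys then coincide with probability at most $n^2/S^4\le S^{-2}$. At this further cost we may take the bijection $\pi$ to be exactly uniform.

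The mask is now uniform and independent of everything else, so $z$ is uniform and independent of $\pi$. The error $e=z+A(z)$ is therefore independent of $\pi$, and it has weight at most $pn$.

Fix $e$ and a chunk, and reveal the positions of the chunk's blocks one block at a time. By (2), at most $\gamma n$ positions are ever revealed. So the density of errors among the unrevealed positions is always at most $p/(1-\gamma)\le p+\gamma$.

Consider the next block. By Hoeffding's inequality for sampling without replacement, it has more than $p'\ell$ errors with probability at most $e^{-2\gamma^2\ell}$. Given its number of errors, its error pattern is uniform among vectors of that weight. The inner decoder restores the block whenever that pattern is decodable. By Lemma 3.1 and (1), the block is therefore not restored with probability at most $\delta/2$, whatever happened in the earlier blocks.

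The number of unrestored blocks in the chunk is thus dominated by a binomial variable with mean $\delta N/2$. By Chernoff's bound, it exceeds $\delta N$ with probability at most $e^{-\delta N/6}\le S^{-3}$. There are at most $n\le S$ chunks, so (a) fails in Experiment 1 with probability at most $3S^{-2}$.

Adding the bounds of C.1, C.2 and C.3 gives $S^{-2}+2S^{-2}+3S^{-2}=6S^{-2}$. This proves Lemma 3.4. ∎
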